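# Crystallization in three dimensions for steep pair potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove zero-temperature crystallization in $\mathbb R^3$ for standard pair potentials that are sufficiently steep. We assume no reference lattice and no three-body term. For Lennard-Jones $(2n,n)$ and Morse potentials with $n$ large, the ground state is a relaxed hexagonal close packing. For $r^{-s}$ with $s$ large, and for the Gaussian at low density, it is the face-centred cubic lattice. We also remove the three-body term from the theorem of Flatley and Theil, which they left as an open problem.

## 1. Introduction

Friedrich, Seitz and Stefanelli [5] classify the ground states of an atomistic energy in $\mathbb R^3$ with a prescribed bond graph and an angular three-body term. The basic question behind such models is whether a crystal forms with neither aid, from a radial pair potential alone. This is the crystallization conjecture [1].

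**Previous results.** Crystallization holds in the plane for sticky disks [9] and for steep Lennard-Jones-like potentials [14]. In dimensions 8 and 24 it holds for completely monotone potentials [3]. In dimension three the following is known.

- Hard spheres are understood through the Kepler conjecture [6, 7] and Fejes Tóth's twelve-neighbour conjecture [8, 2]. These problems have uncountably many optimizers, most of them aperiodic.
- Sütő [13] found periodic ground states for oscillating potentials with compactly supported Fourier transform.
- Flatley and Theil [4] proved that the face-centred cubic lattice (fcc) is optimal when a three-body term enforces the local geometry. They ask whether that term can be omitted [4, §2.1].
- Among Bravais lattices, fcc minimizes the energy of $r^{-s}$ for $s>3$ [10].

To my knowledge, optimality among all configurations in $\mathbb R^3$ was not known for any Lennard-Jones, Morse, inverse-power or Gaussian potential.

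**Definitions.** A finite set $Y$ has energy $E(Y)=\sum_{\{x,y\}\subset Y}V(|x-y|)$. A *periodic configuration* $X$ is a union of $N$ cosets of a lattice $\Gamma$ of covolume $|\Gamma|$. We put
$$E(X)=\tfrac12\sum_{x\in X/\Gamma}\ \sum_{y\in X\setminus\{x\}}V(|x-y|),\qquad W(X)=E(X)/N .$$

Two sets *$\delta$-match* on a region if each point of either set in that region is within $\delta$ of exactly one point of the other set. Given a crystal $\mathcal L$, a particle $x\in X$ is *$(R,\delta)$-crystalline* if $X$ $\delta$-matches a congruent copy of $\mathcal L$ on the open ball $B(x,R)$. We always take $\delta$ at most a tenth of the lattice spacing.

We say that $\mathcal L$ is **the ground state at zero pressure** if:

1. it is the unique minimizer of $W$ among periodic configurations, up to congruence;
2. the minimal $N$-particle energy satisfies $cN^{2/3}\le E_N-NW(\mathcal L)\le CN^{2/3}$ with $c>0$;
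3. for all $R,\delta$, all but $O(N^{2/3})$ particles of any $N$-particle minimizer are $(R,\delta)$-crystalline.

We say that $\mathcal L$, of density $\rho$, is **the ground state at density $\rho$** if:

1. it is the unique minimizer of $W$ among periodic configurations of density $\rho$, up to congruence;
2. the minimal energy of $N$ particles in a cube of volume $N/\rho$ is $NW(\mathcal L)+o(N)$;
3. for all $R,\delta$, all but $o(N)$ particles of any such minimizer are $(R,\delta)$-crystalline.

An *hcp crystal* is a hexagonal close packing whose in-layer and interlayer bond lengths may differ.

**Theorem 1.** For all sufficiently large $n$, each of the potentials
$$r^{-2n}-2r^{-n}\quad\text{(Lennard-Jones)},\qquad e^{-2n(r-1)}-2e^{-n(r-1)}\quad\text{(Morse)}$$
has an hcp crystal as its ground state at zero pressure.

**Theorem 2.**

(a) For $r^{-s}$ with $s$ sufficiently large, fcc is the ground state at every density.

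(b) For $e^{-r^2}$, fcc is the ground state at every sufficiently small density.

(c) Let $V=r^{-2n}-2r^{-n}$ with $n$ sufficiently large. Let $\rho_n$ be the density of the crystal in Theorem 1, and put $\rho_*=32/\sqrt{27}$. The ground state at density $\rho$ is an hcp crystal for $\rho_n\le\rho\le\rho_*$, and is fcc for $\rho\ge(1+5/n)\rho_*$.

**Theorem 3.** For every pair potential in the class of Flatley and Theil (recalled in §9), fcc is the ground state at zero pressure, with no three-body term.

The thresholds come from compactness and are not explicit, so the classical case $n=6$ remains open. The proofs use computer-assisted theorems of Hales, stated below.

The overall plan follows Theil [14] and Flatley–Theil [4]: charge an energy to each defect, then resum the long bonds. There are two new ingredients. The first is a Kepler inequality for slightly overlapping balls that loses nothing where the packing is nearly perfect (§4). The second is a resummation along thin tubes that also applies to the relaxed, non-Bravais hcp crystal (§6).

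## 2. A general criterion

Let $\mathcal L\ni0$ be fcc or an hcp crystal. Its nearest-neighbour bonds fall into classes $o$, of length $a_o$, with $n_o$ bonds per particle. For fcc there is one class, with $n_o=6$. For hcp there are two, with $n_o=3$.

At pressure $p\ge0$ the enthalpy per particle is $h=W(\mathcal L)+p\cdot(\text{volume per particle})$. We call $\mathcal L$ *stationary* if $\partial h/\partial a_o=0$ for each class.

Choose the unit of length so that in-layer bonds have length $1$ and interlayer bonds have length $1+t$, with $t=0$ for fcc. Put
$$\Delta=\pm\big(V(\sqrt{8/3})-3V(\sqrt3)\big),\qquad +\text{ for fcc},\quad -\text{ for hcp}.$$
Let $V$ be $C^1$ and piecewise $C^2$ on $(0,\infty)$, with $V(\infty)=0$. For positive numbers $\alpha,\tau,\sigma$, consider these conditions.

- **(V1)** $p-V(1)=1$. This fixes the unit of energy.
- **(V2)** $V\ge1/\alpha$ on $(0,1-\alpha]$, $\ V\ge-\alpha$ on $[1+\alpha,\infty)$, and $V\ge V(1)-\alpha$ everywhere.
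- **(V3)** For each $a=a_o$ and $|r-1|\le1/10$,
$$V(r)-V(a)-V'(a)(r-a)\ge\min\{(\tfrac12+\tfrac p\alpha)(r-a)^2,\ \tfrac1{20}|r-a|\}.$$
- **(V4)** $|V|,|V'|,|V''|\le\tau$ on $[1.4,1.9]$, $\ |V''(r)|\le\sigma r^{-10}$ for $r\ge1.9$, and $|t|\le\tau\le\alpha$.
- **(V5)** $\tau^2+\sigma\le\alpha\Delta$.

**Theorem 4.** There is an absolute $\alpha_0>0$ with the following property. Suppose $\mathcal L$ is stationary and (V1)–(V5) hold with $\alpha\le\alpha_0$. Then every periodic $X$ satisfies
$$\mathcal G(X):=E(X)+p|\Gamma|-Nh\ \ge\ c(R,\delta)\,\Delta\,N_{R,\delta}(X).\tag{1}$$
Here $c(R,\delta)>0$, and $N_{R,\delta}$ counts the particles of $X/\Gamma$ that are not $(R,\delta)$-crystalline.

**Corollary 5.** If (1) and (V4) hold and $\Delta>0$, then $\mathcal L$ is the ground state at its own density. If also $p=0$, it is the ground state at zero pressure.

*Proof.* If $N_{R,\delta}(X)=0$ for all $R,\delta$, then $X$ is congruent to $\mathcal L$ by compactness. This gives both statements about periodic configurations.

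Let $p=0$. Apply (1) to $Y+L\mathbb Z^3$ and let $L\to\infty$. This gives $E(Y)-NW(\mathcal L)\ge c\Delta N_{R,\delta}(Y)$. Since $V=O(r^{-8})$, the $N$ points of $\mathcal L$ nearest to $0$ have energy $NW(\mathcal L)+O(N^{2/3})$.

It remains to see that $N_{3,1/10}(Y)\ge cN^{2/3}$. Crystalline particles are $\frac12$-separated, so we may assume that $Y$ meets at least $cN$ cubes of a grid of side $2$. By the Loomis–Whitney inequality it meets at least $cN^{2/3}$ parallel columns of cubes. The top particle in each column is not crystalline, because $\mathcal L$ has covering radius less than $0.8$.

Now let $Y$ lie in a cube of volume $L^3=N/\rho$. Periodize it with period $L+\sqrt L$. This adds $o(N)$ to the volume and $O(N^2L^{-4})=o(N)$ to the energy. Hence
$$E(Y)\ge NW(\mathcal L)+c\Delta N_{R,\delta}(Y)-o(N).$$
A piece of $\mathcal L$ compressed by a factor $1-O(1/L)$ gives the matching upper bound. ∎

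**Conventions for §§3–7.** The constants $c,C>0$ are absolute. We first fix a small absolute $\lambda_0$. At the end we choose $\lambda$ small, and then $\alpha$ much smaller than $\lambda$. The constants $c,C$ do not depend on $\lambda$ or $\alpha$.

The hypotheses imply $V(1)\le\alpha$, $p\le2$, $V\ge-2$, $\Delta\le 4\tau$ and $\sigma\le\tau$.

Passing to a sublattice, we assume that $\Gamma$ has no nonzero vector shorter than $1000$. All counts and sums are taken modulo $\Gamma$. Until the last step of §7, **$X$ is $(1-\alpha)$-separated**.

## 3. Local geometry

A *close packing* is a bi-infinite stack of unit triangular layers at spacing $\sqrt{2/3}$, each lying over holes of the previous one. Its volume per point is $v_0=1/\sqrt2$. We use the following elementary facts.

- Space is tiled by regular unit tetrahedra and octahedra with vertices in the packing, called *cells*. Each vertex lies in 8 tetrahedra and 6 octahedra. Each edge lies in two of each.
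- A point of a cell is within $1/\sqrt2$ of some vertex of that cell. It is at least $\sqrt{2/3}$ from every packing point that is not a vertex of the cell.
- Squared distances lie in $\frac13\mathbb Z$. The distances below $\sqrt{11/3}=1.914\ldots$ are $1,\sqrt2,\sqrt{8/3},\sqrt3$. Pairs at the last three distances have $\nu=4,3,2$ common neighbours respectively.
- The *star* $S(x)$ consists of the 19 points within $1.5$ of $x$. These are the vertices of the cells at $x$. The star has *type h* if the layer of $x$ is a mirror plane for it, and *type c* otherwise. The type is constant on each layer. The all-c stacking is fcc and the all-h stacking is hcp.
- Among the twelve neighbours of $x$, the numbers of pairs at distances $(\sqrt2,\sqrt{8/3},\sqrt3)$ are $(12,0,24)$ for type c and $(12,3,18)$ for type h.

The symmetry group $G$ of $\mathcal L$ is transitive on points. The stabilizer $G_0$ of $0$ realizes all $g$ symmetries of the ideal star, where $g=48$ for fcc and $g=12$ for hcp. It is transitive on the bonds at $0$ of each class. We write $S_0$ for the star of $0$ in $\mathcal L$.

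For a displacement $u$ and a pair $e=\{i,j\}$, put $\partial_eu=(u(i)-u(j))\cdot(i-j)/|i-j|$. The regular tetrahedron and octahedron are infinitesimally rigid. With the inverse function theorem this gives:

**(R)** Two nearly regular cells are congruent up to an error at most $C$ times the largest difference of corresponding edge lengths. A displacement of a nearly regular cell differs from an infinitesimal rigid motion by at most $C\max_e|\partial_eu|$.

A rigid motion is controlled by its values on a triangular face. So (R) extends to face-connected unions of boundedly many cells.

Call $x\in X$ *charted* if $X$ $\lambda_0$-matches a close packing containing $x$ on $B(x,50)$. Near such an $x$ we transfer cells, edges, stars and types to $X$. They can be read off from the graph of pairs at distance less than $1.2$, so they do not depend on the chart. Distinct cells have disjoint interiors, since two cells that meet lie in a common chart.

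We use two known theorems on packings of equal balls. No ball touches more than twelve others [12]. A nonempty packing in which every ball touches twelve others is a close packing (Hales [8]; see also [2]).

**Lemma 6.** There are absolute constants $\lambda_1>0$ and $R_1\ge2$ such that the following holds for $\alpha\le\lambda_1$. Each particle has at most twelve others within distance $1+\lambda_1$. If every particle within $R_1$ of $x$ has twelve, then $x$ is charted.

*Proof.* Otherwise take counterexamples with $x=0$, $\lambda_1\to0$ and $R_1\to\infty$. A subsequence converges locally to a $1$-separated set, which contradicts one of the two theorems. ∎

For charted $x$, let $\xi(x)$ be the maximum of $\big||e|-1\big|$ over the edges of the cells at $x$. For other $x$ put $\xi(x)=1$. Call $x$ *good* if $\xi(x)<\lambda$ and *bad* otherwise. Let $n_b$ be the number of bad particles.

A *bond* of $X$ is a pair at distance less than $1+\lambda$. Let $N_1$ be the number of bonds. A good particle has twelve bonds. Conversely, if all particles within $R_1$ of $x$ have twelve bonds, then $x$ is charted and every edge of its star is a bond, so $x$ is good. Therefore
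$$c\,n_b\le 6N-N_1\le6n_b.\tag{2}$$

## 4. A Kepler inequality for overlapping balls

This section is needed only when $p>0$, apart from the definitions of $v$ and $\ell$.

For charted $x$ put
$$v(x)=\sum_{P\ni x}\frac{\operatorname{vol}P}{\#P},\qquad \ell(x)=\sum_{P\ni x}\frac{\beta_P}{\#P}\sum_{e\subset P}(|e|-1).$$
The sums run over the cells at $x$, and $\#P$ is the number of vertices. The number $\beta_P$ is the derivative of the volume of the regular cell with respect to one edge length. By symmetry and scaling, it equals $1/(12\sqrt2)$ for tetrahedra and $1/(6\sqrt2)$ for octahedra. The four cells around an edge thus have total coefficient $\beta=1/(2\sqrt2)$.

We have $v=v_0+\ell+O(\xi^2)$. All coefficients in $\ell$ are positive and $|e|\ge1-\alpha$. Hence
$$v(x)-v_0\ge c\,\xi(x)\qquad\text{if $x$ is charted and bad.}\tag{3}$$

We need the local form of the Kepler conjecture, rescaled to balls of diameter $1$. A $1$-separated set is *saturated* if no point can be added to it.

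**Theorem H** (Hales [6], Hales–Ferguson [7]). To each saturated $1$-separated set $\Lambda$ one can associate, covariantly under translations:

- sets $VC(x)\subset B(x,2)$, for $x\in\Lambda$, which tile space;
- a family $\mathcal Q$ of tetrahedra with vertices in $\Lambda$ and edges of length at most $\sqrt2$;
- uniformly bounded numbers $A(Q,x)$, for $x$ a vertex of $Q\in\mathcal Q$, with $\sum_xA(Q,x)=0$.

The quantity $w(x)=\operatorname{vol}VC(x)+\sum_{Q\ni x}A(Q,x)$ has these properties.

**(H1)** $w(x)\ge v_0$. For each $\delta>0$ there is $c_\delta>0$ such that $w(x)\ge v_0+c_\delta$ unless $x$ has twelve other points within $1+\delta$.

**(H2)** Suppose that in $B(x,8)$ the set $\Lambda$ is a small perturbation of a close packing and has no distance in $(1.2,\sqrt2\,]$. Then $VC(x)$ is the Voronoi cell, and the members of $\mathcal Q$ at $x$ are the eight tetrahedral cells. For these, $A(Q,x)$ is a smooth function of the vertices of $Q$ that vanishes when $Q$ is regular.

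Here is how this statement corresponds to [6]. The objects are the $V$-cells, the $Q$-system and the function $A_1$ of §§2–5. Hales's score is a decreasing affine function of $w$. It is continuous on the compact space of decomposition stars (Lemma 5.9). It is maximal only when the twelve neighbours form the fcc or hcp kissing arrangement (Theorem 6.1 and Corollary 6.3). This gives (H1).

Property (H2) is read off from the definitions. The distance assumption excludes "quarters", so the only "barriers" are faces of cells. No point is separated by such a face from its nearest vertex, so $VC(x)$ is the Voronoi cell. A nearly regular tetrahedron is scored by its compression. Then $A_1$ is smooth, and at a regular tetrahedron its four values are equal and sum to zero.

Hales's score was previously used to penalize defects in a hard-core lattice model in [11].

**Proposition 7.** For $\lambda$ small and $\alpha\le c\lambda$,
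$$|\Gamma|\ \ge\ \sum_{x\text{ good}}v(x)+(v_0+c\lambda)\,n_b .$$

The point is that there is no error of order $\alpha N$.

*Proof.* For $\lambda\le\mu\le1$ put
$$n(\mu)=\#\{x:\xi(x)\ge\mu\},\qquad F(\mu)=|\Gamma|-Nv_0-\sum_{\xi(x)<\mu}(v(x)-v_0).$$
Thus $n(\lambda)=n_b$, and $n(1)$ counts the uncharted particles. We must show $F(\lambda)\ge c\lambda n_b$.

*Step 1.* We claim that there is an absolute $\mu_1>0$ such that
$$F(\mu)\ge c\,n(1)-C\mu\,n(\mu)\qquad(\lambda\le\mu\le\mu_1).\tag{4}$$

Call $x$ *deep* if all particles within distance $10$ of it have $\xi<\mu$. At most $Cn(\mu)$ particles are not deep.

Let $\zeta=1+C_1\mu$. For a suitable absolute $C_1$, the set $\zeta X$ is $1$-separated. Moreover, by (R), its octahedra near deep particles have all diagonals longer than $\sqrt2$. Add orbits of $\zeta\Gamma$ until the set becomes a saturated periodic set $\Lambda$. No point is added within distance $8$ of a deep particle, since the covering radius there is less than $1$. So (H2) applies at every deep particle.

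Near a deep particle, each cell is covered by the Voronoi cells of its own vertices. Hence for deep $x$,
$$w(\zeta x)-\zeta^3v(x)=\sum_{P\ni x}T(P,x),$$
where
$$T(P,x)=\zeta^3\Big(\operatorname{vol}(P\cap \mathrm{Vor}(x))-\frac{\operatorname{vol}P}{\#P}\Big)+A(\zeta P,\zeta x)$$
and $A=0$ for octahedra.

The numbers $T(P,\cdot)$ sum to zero over the vertices of $P$. They are Lipschitz in the shape of $P$ and vanish when $P$ is regular, so they are $O(\mu)$. When we sum over deep $x$, only cells with a non-deep vertex contribute. Therefore
$$\sum_{x\text{ deep}}w(\zeta x)\ge\zeta^3\sum_{x\text{ deep}}v(x)-C\mu\,n(\mu).$$

Call a point of $\Lambda$ *exceptional* if it was added, or if it has fewer than twelve others within $1+\lambda_1$. Deep particles are not exceptional when $\mu_1$ is small. By Lemma 6, every uncharted particle has an exceptional point within bounded distance. So there are at least $c\,n(1)$ exceptional points. By (H1),
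$$\zeta^3|\Gamma|=\sum_{\Lambda/\zeta\Gamma}w\ \ge\ \sum_{x\text{ deep}}w(\zeta x)+v_0\,\#\{x\in X\text{ not deep}\}+c\,n(1).$$
Divide by $\zeta^3=1+O(\mu)$, and use $|v-v_0|\le C\mu$ for the non-deep particles with $\xi<\mu$. This proves (4).

*Step 2.* We remove the error in (4) by averaging over $\mu$. Let $\Xi=\sum_{x\text{ bad}}\xi(x)$.

By (3), $F(\lambda)\ge F(\mu)$ for $\mu\ge\lambda$. Also $\int_\lambda^{\mu_1}n(\mu)\,d\mu\le\Xi$. Averaging (4) against $d\mu/\mu$ gives
$$F(\lambda)\ge c\,n(1)-\frac{C\,\Xi}{\log(\mu_1/\lambda)}.\tag{5}$$
Since cells have disjoint interiors, $F(1)\ge-v_0n(1)$. So (3) also gives
$$F(\lambda)\ge c\,\Xi-C\,n(1).\tag{6}$$
Add a small absolute multiple of (6) to (5), so that the coefficient of $n(1)$ is nonnegative. For $\lambda$ small we obtain $F(\lambda)\ge c\,\Xi\ge c\lambda n_b$. ∎

## 5. The short-range energy

Put $U(r)=V(r)-V(1)+p\beta(r-1)$. For good $x$ define
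$$q(x)=\sum_{\{y,z\}}\frac{V(|y-z|)}{\nu(y,z)}+p\big(v(x)-v_0-\ell(x)\big).$$
The sum runs over pairs of neighbours of $x$ whose distance in the chart is $\sqrt2$, $\sqrt{8/3}$ or $\sqrt3$.

Call a bond *interior* if all particles within distance $3$ of its endpoints are good. At most $Cn_b$ bonds are not interior. Let $E_{\rm far}$ be the contribution to $E$ of pairs at distance at least $1.9$, and let $W_{\rm far}$ be the corresponding part of $W(\mathcal L)$.

**Proposition 8.**
$$E-E_{\rm far}+p|\Gamma|\ \ge\ N\big(6V(1)+pv_0\big)+\sum_{e\text{ interior}}U(|e|)+\sum_{x\text{ good}}q(x)+(c\lambda-C\alpha)n_b.$$

*Proof.* The bonds contribute $N_1V(1)+\sum_e(V(|e|)-V(1))$. By (2),
$$N_1V(1)\ge6NV(1)+c\,(-V(1))_+\,n_b-6\alpha n_b.$$
Bound $p|\Gamma|$ by Proposition 7. Since $p+(-V(1))_+\ge1$, the two gains add up to at least $c\lambda n_b$.

In $\sum_{\rm good}\ell(x)$, an interior bond has coefficient $\beta$, which produces $U(|e|)$. Any other bond has a coefficient $\beta'\in[0,\beta]$. For it, $V(|e|)-V(1)+p\beta'(|e|-1)\ge-C\alpha$ by (V2).

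Finally, consider pairs at distance in $[1+\lambda,1.9)$. Such a pair has total weight exactly $1$ in $\sum q(x)$ if all nearby particles are good. There are at most $Cn_b$ other such pairs. Each has weight in $[0,1]$ and satisfies $V\ge-\alpha$. ∎

## 6. The long-range energy

Call a good particle *right* if it has the type of $\mathcal L$, and *wrong* otherwise. Let $n_w$ be the number of wrong particles.

A *frame* at a right particle $x$ is a bijection $\phi:S_0\to S(x)$ with $\phi(0)=x$ that changes no distance by more than $1/100$. Distinct distances in an ideal star differ by more than $1/20$. So frames correspond to isometries of ideal stars. There are therefore exactly $g$ frames at $x$, and a frame is determined by its values on one tetrahedral cell. Let $\mathcal F$ be the set of all frames.

Frames assign a class $o$ to every bond $e$ in the star of a right particle, and we put $a_e=a_o$. This is consistent. Indeed, for hcp, two right particles whose stars contain $e$ lie in a common chart, and both classify $e$ according to whether it lies in a layer of that chart. For all other bonds put $a_e=1$. Define
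$$\varepsilon_e=|e|-a_e,\qquad \mathcal E=\sum_{\text{bonds}}\varepsilon_e^2 .$$
Note that $|\varepsilon_e|\le2\lambda$.

For right $x$, let $\eta(x)$ be the least $\delta\le1/10$ such that $X$ $\delta$-matches $\gamma\mathcal L$ on $B(x,10)$ for some isometry $\gamma$ with $\gamma0=x$. If there is no such $\delta$, or if $x$ is not right, put $\eta(x)=1$.

Suppose all particles within distance $20$ of $x$ are right. Then the chart at $x$ has the stacking of $\mathcal L$ on $B(x,15)$. By (R), $\eta(x)\le C\max|\varepsilon_e|$, the maximum being over nearby bonds. Hence
$$M:=\mathcal E+\sum_x\eta(x)^2\le C(\mathcal E+n_w+n_b).\tag{7}$$

If $\eta(x)\le1/200$, each frame $\phi$ at $x$ is induced by an optimal isometry $\gamma_\phi$, obtained by composing one optimal isometry with an element of $G_0$. Otherwise let $\gamma_\phi$ be any isometry sending $0$ to $x$.

For a segment $I$, let $D(I)$ be the sum of $\eta(z)$ over the particles within distance $3$ of $I$. Define $D'(I)$ in the same way with distance $4$.

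**Lemma 9.** There is an absolute $c_0>0$ with the following property. Let $\phi$ be a frame at $x$, and let $I$ be a segment from $x$ of length $d\ge1$. Suppose $D=D(I)\le c_0/d$. Then $X$ and $\gamma_\phi\mathcal L$ match within $CdD\le1/200$ on the $5$-neighbourhood of $I$.

Moreover, let $\Phi(j)$ be the particle matched to $\gamma_\phi j$. Then $u(j)=\gamma_\phi^{-1}\Phi(j)-j$ changes by at most $CD$ along each bond.

*Proof.* We start with an observation. If an isometry moves each point of $S_0$ to within $\delta\le1/200$ of $\mathcal L$, then it induces a frame of $\mathcal L$ itself. That frame is the restriction of some $s\in G$. So the isometry differs from $s$ by $O(\delta)$, both at $0$ and in its linear part.

Divide $I$ by points $z_0=x,z_1,\dots$ at spacing between $\frac12$ and $1$. We choose particles $x_i$ with $|x_i-z_i|\le1$, and isometries $\gamma_i$ such that $X$ $\eta(x_i)$-matches $\gamma_i\mathcal L$ on $B(x_i,10)$. Start with $x_0=x$ and $\gamma_0=\gamma_\phi$.

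Given $\gamma_i$, the particle $x_{i+1}$ exists because $\mathcal L$ has covering radius less than $0.8$. Take an optimal isometry at $x_{i+1}$. By the observation, we can compose it with an element of $G$ to obtain $\gamma_{i+1}$ such that $\gamma_{i+1}^{-1}-\gamma_i^{-1}$ is $O(\eta(x_i)+\eta(x_{i+1}))$, both at $x_{i+1}$ and in its linear part.

Each particle occurs boundedly often among the $x_i$. Summing over the steps, $\gamma_i^{-1}-\gamma_0^{-1}$ has linear part $O(D)$ and is $O(dD)$ on $B(x_i,10)$. Both claims follow. ∎

Put $f_o=n_o^{-1}\,\partial W_{\rm far}/\partial a_o$, so that $|f_o|\le C\sigma$.

**Proposition 10.**
$$\Big|E_{\rm far}-NW_{\rm far}-\tfrac12\sum_{x\text{ right}}\ \sum_{e\ni x}f_{o(e)}\,\varepsilon_e\Big|\le C\sigma M .$$

*Proof.* By (V4), $|V|\le\sigma r^{-8}$ and $|V'|\le\sigma r^{-9}$ for $r\ge1.9$. We estimate the errors from lengths in $(d/2,d]$ and then sum over dyadic $d$.

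*Step 1: counting segments.* Fix $z$. Consider segments $[x,y]$ of length at most $d$ that pass within distance $4$ of $z$. Here $x\in X$, and $y$ ranges over a $\frac12$-separated set that may depend on $x$.

Given $x$, the point $y$ lies in a cylinder of length $d$ and radius $Cd/(1+|x-z|)$. This leaves at most $Cd^3/(1+|x-z|)^2$ choices. Summing over $|x-z|\le d+4$ gives at most $Cd^4$ segments.

By Cauchy–Schwarz, $D'(I)^2\le Cd\sum\eta(z)^2$, summed over $z$ within distance $4$ of $I$. So any such family of segments of length at most $d$ satisfies
$$\sum_I D'(I)^2\le Cd^5M.\tag{8}$$

Call a pair $x,y$ with $|x-y|\ge1.9$ *regular* if $|x-y|\,D([x,y])\le c_0$. By (8), at most $Cd^7M$ pairs of length in $(d/2,d]$ are irregular. They contribute $O(\sigma d^{-1}M)$ to $E_{\rm far}$.

*Step 2: labelling the regular pairs.* Let $k\in\mathcal L$ with $|k|\ge1.9$. The cells of $\mathcal L$ that meet the open $\frac12$-neighbourhood of $[0,k]$ form a face-connected family of $O(|k|)$ cells. Let $K_k$ be their vertex set, and let $T_k$ be the union of the stars of the points of $K_k$.

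Let $\mathcal C_k$ be the set of maps $\Phi:T_k\to X$ that are within $1/200$ of an isometry and for which $(\Phi(0),\Phi(k))$ is regular.

For such $\Phi$ and $j\in K_k$, the particle $\Phi(j)$ has $\eta<1$, so it is right. The restriction of $\Phi$ to the star of $j$ is then a frame, up to an element of $G$. Adjacent stars share a tetrahedron. Therefore **$\Phi$ is determined by its restriction to any one of these stars**.

We claim that each ordered regular pair $(x,y)$ comes from exactly $g$ pairs $(k,\Phi)$, one for each frame $\phi$ at $x$.

For existence, apply Lemma 9 to $[x,y]$. It matches $y$ to some $\gamma_\phi k$. We have $|k|\ge1.9$ because $\mathcal L$ has no distance in $[1.8,1.91]$.

For uniqueness, any candidate $\Phi$ maps $K_k$ into the $3$-neighbourhood of $[x,y]$. Proceeding star by star from $\phi$, it must agree with the map of Lemma 9. That map is injective, so $k$ is determined too.

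The regular pairs therefore contribute
$$\frac1{2g}\sum_k\sum_{\Phi\in\mathcal C_k}V(|\Phi(k)-\Phi(0)|).\tag{9}$$

Let $m_k=|\mathcal F|-|\mathcal C_k|\ge0$. If a frame $\phi$ at $x$ satisfies $2|k|D'([x,\gamma_\phi k])\le c_0$, then Lemma 9 extends it to an element of $\mathcal C_k$. So (8) gives
$$\sum_{|k|\le d}m_k\le Cd^7M.\tag{10}$$

*Step 3: linearization.* Apply (R) along a chain of cells from $0$ to $k$. Every displacement $u$ satisfies $|\partial_{\{0,k\}}u|\le C|k|\sum_e|\partial_eu|$, where $e$ runs over the edges of the cells defining $K_k$. By duality there are numbers $c_{k,e}$ with
$$\partial_{\{0,k\}}u=\sum_ec_{k,e}\,\partial_eu\quad\text{for all }u,\qquad\sum_e|c_{k,e}|\le C|k|^2.\tag{11}$$
Taking for $u$ the derivative of the crystal with respect to $a_o$ shows that
$$\sum_{e\in o}c_{k,e}=\partial|k|/\partial a_o.\tag{12}$$

Now let $\Phi\in\mathcal C_k$, and let $u$ and $D$ be as in Lemma 9. Then $\varepsilon_{\Phi e}=\partial_eu+O(D^2)$, and
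$$|\Phi(k)-\Phi(0)|-|k|=\partial_{\{0,k\}}u+O(|k|D^2)=O(|k|D).$$
Taylor's formula and (11) give
$$V(|\Phi(k)-\Phi(0)|)=V(|k|)+V'(|k|)\sum_ec_{k,e}\,\varepsilon_{\Phi e}+O(\sigma|k|^{-7}D^2).$$
Insert this into (9) and treat the three terms in turn.

By (8), the remainders contribute $O(\sigma d^{-2}M)$ at scale $d$.

The constant terms give $NW_{\rm far}+O(\sigma M)$. This follows from (10) and $gN-|\mathcal F|=g(n_w+n_b)\le gM$.

For the linear terms, fix $k$ and an edge $e$ of class $o$. Write $e=se'$, with $s\in G$ and $e'$ a bond at $0$. The map $\Phi\mapsto\Phi\circ s|_{S_0}$ injects $\mathcal C_k$ into $\mathcal F$, so it omits exactly $m_k$ frames. By Cauchy–Schwarz,
$$\sum_{\Phi\in\mathcal C_k}\varepsilon_{\Phi e}=\sum_{\phi\in\mathcal F}\varepsilon_{\phi e'}+O\big(\sqrt{m_k\mathcal E}\big).$$
Since $G_0$ is transitive on the $2n_o$ bonds of class $o$ at $0$,
$$\sum_{\phi\in\mathcal F}\varepsilon_{\phi e'}=\frac g{2n_o}\sum_{x\text{ right}}\ \sum_{e''\ni x,\ e''\in o}\varepsilon_{e''}.$$
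By (12), these main terms add up to the linear term in the proposition. By (10) and (11), the errors at scale $d$ total at most
$$C\sigma d^{-9}\,d^2\,(d^3\cdot d^7M)^{1/2}\mathcal E^{1/2}\le C\sigma d^{-2}M.$$
All errors are summable over dyadic $d$. ∎

## 7. Proof of Theorem 4

*Step 1: expansion of $q$.* For each type, $q$ is an isometry-invariant function of the 19 positions in the star. Its values at the ideal stars are
$$q_c=3V(\sqrt2)+12V(\sqrt3),\qquad q_h=3V(\sqrt2)+V(\sqrt{8/3})+9V(\sqrt3).$$
So the wrong type exceeds the right type by exactly $\Delta$.

The gradient of $q$ is $O(\tau)$ at the ideal stars, and it has Lipschitz constant $C(p+\tau)$ nearby. Since $|t|\le\tau$, it is also $O(\tau)$ at $S_0$. Thus $q(S_0)$ differs from its ideal value by $O(\tau|t|)$.

The differential of $q$ vanishes on infinitesimal rigid motions. By (R), at $S_0$ and at the ideal wrong star we can write it as $\sum_eb_e\,\partial_eu$ with $|b_e|\le C\tau$. By averaging, we take the $b_e$ invariant under the symmetries of the star. Taylor's formula and (R) now give
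$$\sum_{x\text{ good}}q(x)\ge Nq(S_0)+(\Delta-C\tau|t|)n_w+\sum_{x\text{ good}}\ \sum_{e\subset S(x)}b_{x,e}\,\varepsilon_e-C(p+\tau)\mathcal E-C\tau n_b.\tag{13}$$

*Step 2: stationarity.* For all bond lengths $a_o$ near $1$, the crystal has enthalpy
$$h=6V(1)+pv_0+\sum_on_oU(a_o)+q(S_0)+W_{\rm far}.\tag{14}$$
Let $b_o$ be the sum of the coefficients $b_e$ of one bond of class $o$ over all stars of $\mathcal L$ that contain it. Differentiating (14) and using stationarity gives
$$U'(a_o)+b_o+f_o=0.\tag{15}$$
In particular $U'(a_o)=O(\tau)$. Applying (V3) at $a=1$ and at $a=1+t$ then gives $U(1+t)=O(\tau|t|)$. It follows that $|h|\le C$.

*Step 3: summation.* Let $\mathcal E^\circ$ be the part of $\mathcal E$ that comes from interior bonds. Then $\mathcal E\le\mathcal E^\circ+C\lambda^2n_b$.

Fix an absolute constant $\kappa$, to be chosen shortly. For $\lambda$ and $\alpha$ small, (V3) and $|\varepsilon_e|\le2\lambda$ give
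$$U(|e|)\ge U(a_e)+U'(a_e)\varepsilon_e+(\tfrac12+\kappa p)\varepsilon_e^2 .$$
Since $U(1)=0$, we also have
$$\sum_{e\text{ interior}}U(a_e)=N\sum_on_oU(a_o)+O\big(\tau|t|(n_w+n_b)\big).$$

Combine these with Propositions 8 and 10, (13) and (14). Linear terms on non-interior bonds are $O(\tau n_b)$ in total. Writing $L_e$ for the total coefficient of $\varepsilon_e$, we get
$$\begin{aligned}\mathcal G(X)\ge{}&(c\lambda-C\lambda^2-C\alpha)n_b+(\Delta-C\sigma-C\tau|t|)n_w\\&+(\tfrac12+\kappa p-Cp-C\alpha)\mathcal E^\circ+\sum_{e\text{ interior}}L_e\varepsilon_e .\end{aligned}$$
Take $\kappa=C$, then fix $\lambda$ small, and then take $\alpha$ small. Using $L\varepsilon\ge-\frac9{20}\varepsilon^2-\frac59L^2$, we obtain
$$\mathcal G(X)\ge c\lambda n_b+\tfrac1{40}\mathcal E^\circ+(\Delta-C\sigma-C\tau|t|)n_w-\tfrac59\sum_{e\text{ interior}}L_e^2.\tag{16}$$

We always have $|L_e|\le C\tau$. If all particles within distance $10$ of $e$ are right, then $L_e$ equals the left side of (15), so it **vanishes exactly**. Hence $\sum L_e^2\le C\tau^2(n_w+n_b)$. By (V5) and (7),
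$$\mathcal G(X)\ge c'\Delta\sum_x\eta(x)^2,\tag{17}$$
where $c'>0$ is absolute now that $\lambda$ is fixed.

*Step 4: arbitrary configurations.* We remove the separation assumption by an argument of Theil [14].

Let $m$ be the largest number of particles in a ball of diameter $1-\alpha$, and suppose $m\ge2$. Delete the orbit of one particle in such a ball. Every unit cube contains at most $Cm$ particles. So by (V2) and (V4), the deletion lowers $E$ by at least
$$\frac{m-1}{2\alpha}-Cm\ge h+1 .$$
Repeating this, we reach a separated configuration $X'$ with $\mathcal G(X)\ge\mathcal G(X')+\#\{\text{deleted particles}\}$.

Let $x\in X'$. Suppose no deleted particle lies within $R+1$ of $x$. Suppose also that $\sum\eta^2$ over $X'\cap B(x,R+5)$ is below a suitable constant depending on $R,\delta$. Applying Lemma 9 to all segments from $x$ of length $R+1$, with one fixed frame, shows that $x$ is $(R,\delta)$-crystalline in $X$. Hence
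$$N_{R,\delta}(X)\le C(R,\delta)\Big(\#\{\text{deleted particles}\}+\sum_{X'}\eta^2\Big).$$
Together with (17), this proves (1). ∎

## 8. Proofs of Theorems 1 and 2

After rescaling length and energy, every potential in these theorems has the form
$$V=\chi^2-\theta\chi,\qquad\chi=e^{-n\psi(r)},\qquad\psi\in\{\log r,\ r-1,\ (r^2-1)/2\}.$$
We take $0\le\theta\le5/2$. All estimates below are uniform in $\theta$ as $n\to\infty$. Put
$$\theta_c=\chi(\sqrt{8/3}),\qquad\tau_0=Cn^2\chi(1.4)\big(\chi(1.4)+\theta\big),\qquad\sigma_0=Cn^2\chi(1.9)\big(\chi(1.9)+\theta\big).$$
For suitable $C$, the derivative bounds in (V4) hold with $\tau_0$ and $\sigma_0$. Both numbers are exponentially small.

*Stationary crystals.* An hcp crystal has volume per particle $\bar v=\frac{\sqrt3}2a_1^2(a_2^2-a_1^2/3)^{1/2}$. Both partial derivatives of $\bar v$ equal $3\beta$ at $(1,1)$. Its energy $W$ is $3V(a_1)+3V(a_2)$ plus a term that is $O(\tau_0)$ in $C^2$ near $(1,1)$. Consider
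$$\Psi(t)=\frac{\partial_2W}{\partial_2\bar v}-\frac{\partial_1W}{\partial_1\bar v}\quad\text{at }(a_1,a_2)=(1,1+t).$$
We have $\Psi(0)=O(\tau_0)$. For $|t|\le n^{-2}$ we have $V''(1+t)=(4-\theta+o(1))n^2$ and $V'(1+t)=O(n)$, so $\Psi'\ge n^2$. Thus $\Psi$ has a unique root in this interval. It satisfies $t=O(\tau_0/n^2)$ and depends continuously on $(n,\theta)$.

The corresponding crystal is stationary at the pressure
$$p=-\partial_1W/\partial_1\bar v=2\sqrt2\,n(2-\theta)+o(1).\tag{18}$$
The unit fcc lattice is stationary at a pressure with the same asymptotics.

**Lemma 11.** Let $\mathcal L$ be fcc if $\theta\le\theta_c/2$, and the hcp crystal above if $\theta\ge3\theta_c/2$. Suppose $p\ge0$, and put $Z=p-V(1)$. For $n$ large, $(V/Z,p/Z)$ satisfies (V1)–(V5) with $\alpha=\alpha_0$.

*Proof.* Put $\omega=2-\theta$. By (18), $\omega\ge-o(1/n)$ and $Z=1+(2\sqrt2\,n-1)\omega+o(1)$. So $\frac12\le Z\le Cn$.

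Condition (V1) holds by definition. Condition (V4) holds with $\tau=\tau_0/Z$ and $\sigma=\sigma_0/Z$.

The first two parts of (V2) follow from the exponential growth and decay of $\chi$. For the third, $V-V(1)\ge-\omega^2/4$ and $\omega^2/Z\to0$.

For (V5), note that $V(\sqrt{8/3})=\theta_c(\theta_c-\theta)$ and $|V(\sqrt3)|=o(1)\,\theta_c(\theta_c+\theta)$. In both cases this gives $Z\Delta\ge\theta_c(\theta_c+\theta)/6$. Each of the three functions $\psi$ satisfies
$$2\psi(1.4)>\psi(\sqrt{8/3}),\qquad\psi(1.9)>\psi(\sqrt{8/3}).$$
So $\chi(1.4)^2$ and $\chi(1.9)$ are at most $e^{-cn}\theta_c$. Hence $\tau^2+\sigma=o(\Delta)$.

For (V3), write $\varepsilon=r-a$ and $\omega'=2\chi(a)-\theta=\omega+o(1/n)$. Then
$$V(r)-V(a)-V'(a)\varepsilon=J^2+\omega'J_1,\qquad J=\chi(r)-\chi(a),\quad J_1=J-\chi'(a)\varepsilon.$$
The function $y\mapsto\chi(a+y/n)$ tends to $e^{-y}$ in $C^2[-1,1]$. Also $\chi$ is decreasing and convex on $[0.9,1.1]$. Therefore
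$$|J|\ge\tfrac12\min(n|\varepsilon|,1),\qquad\tfrac14\min(n^2\varepsilon^2,n|\varepsilon|)\le J_1\le CnJ^2.$$
Since $\omega'\ge-o(1/n)$, we obtain
$$J^2+\omega'J_1\ge\tfrac15\min(n^2\varepsilon^2,1)+\tfrac14\omega'_+\min(n^2\varepsilon^2,n|\varepsilon|).$$
As $Z\le1.2+3n\omega'_+$, the right side is at least $\frac Z{12}\min(n\varepsilon^2,|\varepsilon|)$. Since $p/Z\le3$, this gives (V3) for large $n$. ∎

By Theorem 4 and Corollary 5, it remains to identify the parameters.

*Proof of Theorem 1.* Rescale lengths by $a$. The Lennard-Jones potential then has $\theta=2a^n$. The Morse potential has exponent $na$ and $\theta=2e^{n(a-1)}$. Vary $a$ so that $\theta$ runs from $3/2$ to $5/2$. By (18), the pressure of the hcp crystal changes sign. Apply Lemma 11 at a zero of the pressure. ∎

*Proof of Theorem 2.* For (a), take $\theta=0$, $\psi=\log r$ and $n=s/2$. For (b), take $\theta=0$, $\psi=(r^2-1)/2$ and $n=a^2$, where $a$ is the fcc bond length at the given density.

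For (c), we have $\theta=2a^n$ and $\theta_c=(3/8)^{n/2}$. The crystal has density
$$\sqrt2\,a^{-3}(1+O(t))=\rho_*\,(2\theta_c/\theta)^{3/n}(1+O(t)).$$
Let $\theta$ run from $3\theta_c/2$ to the first zero of the hcp pressure. The density varies continuously from a value above $\rho_*$ to $\rho_n$, and Lemma 11 applies throughout. For fcc, $\rho\ge(1+5/n)\rho_*$ gives $\theta/\theta_c\le2e^{-5/3}+o(1)<1/2$. ∎

## 9. Proof of Theorem 3

Write $\tau^4$ for the small parameter in [4, Definition 2.1]. The pair potentials there satisfy $V(1)=-1$ and $V(\infty)=0$, and the unit fcc lattice is optimal among its dilates. In addition,
$$V\ge\tau^{-4}\text{ on }(0,1-\tau^4],\qquad V''\ge1\text{ on }(1-\tau^4,1+\tau^4),$$
$$|V''|\le\tau\text{ on }[1+\tau^4,\sqrt{7/2}\,],\qquad|V''|\le\tau^4r^{-10}\text{ for }r\ge\sqrt{7/2},$$
and $\Delta=V(\sqrt{8/3})-3V(\sqrt3)\ge\tau^2$. We do not need their further assumption $V'(\sqrt3)\ge0$. As in [4], $\tau$ is sufficiently small.

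Take $p=t=0$ and $\sigma=\tau^4$. Stationarity gives $V'(1)=O(\tau)$, so (V1)–(V4) hold with $\alpha=C\tau$. Also $\sigma\le\tau^2\Delta$.

Only the bound $\tau^2\le\alpha\Delta$ may fail, and it was used only after (16). So it suffices to prove
$$\sum L_e^2\le0.9\,\tau^2n_w+C\tau^2n_b.\tag{19}$$
Indeed, (16) then leaves a coefficient at least $\Delta/3$ in front of $n_w$, and (17) follows as before.

To prove (19) we choose the coefficients $b_e$ explicitly. Put $H=\sqrt{2/3}$. The following formulas hold to first order in the edge strains.

- The sum of the two diagonals of a unit square changes by $\frac1{\sqrt2}\sum_{\rm sides}\varepsilon$.
- A $\sqrt3$-pair is the long diagonal of a planar rhombus. Its length changes by $\frac1{\sqrt3}\big(\sum_{\rm sides}\varepsilon-\varepsilon_{\text{short diagonal}}\big)$.
- A $\sqrt{8/3}$-pair joins the apexes of a triangular bipyramid. Its length changes by $\frac1{3H}\sum_{\rm lateral}\varepsilon-\frac2{9H}\sum_{\rm base}\varepsilon$.

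Now count these figures around a bond of a close packing.

- Every bond is a side of two squares, whatever the stacking.
- An in-layer bond is a side of eight rhombi. In a c-layer it is the short diagonal of two rhombi. In an h-layer it is the short diagonal of one rhombus and a base edge of one bipyramid.
- An interlayer bond with $j$ endpoints of type h is the short diagonal of two rhombi, a side of $8-2j$ rhombi, and a lateral edge of $j$ bipyramids.

Let $e$ be a bond with only good particles within distance $10$. Subtract the fcc identity (15). Up to an error $O(\sigma)$,
$$L_e=\begin{cases}j\Big(\dfrac{V'(\sqrt{8/3})}{3H}-\dfrac{2V'(\sqrt3)}{\sqrt3}\Big)&\text{for an interlayer bond},\\[2mm]\dfrac{V'(\sqrt3)}{\sqrt3}-\dfrac{2V'(\sqrt{8/3})}{9H}&\text{in an h-layer},\\[2mm]0&\text{in a c-layer}.\end{cases}$$
The error is zero unless a wrong particle lies within distance $10$.

Integrating $V''$ inward from $\sqrt{7/2}$ gives $|V'(\sqrt3)|\le0.14\tau$ and $|V'(\sqrt{8/3})|\le0.24\tau$. So the first two expressions are at most $0.26j\tau$ and $0.15\tau$ in absolute value.

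Each wrong particle has six interlayer bonds and accounts for three in-layer bonds. Since $j^2\le2j$,
$$\sum L_e^2\le\big(12\cdot0.26^2+3\cdot0.15^2+O(\tau^3)\big)\tau^2n_w+C\tau^2n_b.$$
The bracket is below $0.9$ for small $\tau$. This proves (19), hence (1), and Corollary 5 gives Theorem 3. ∎
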